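\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fM}{\mathfrak{M}}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}

\title{Linear parts of resolutions over local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(R,\fm,k)$ be a commutative Noetherian local ring and let $F$ be the minimal free resolution of $k$. We show that the homology of the linear part of $F$ computes the Betti numbers of the tangent cone of $R$ over a commutative differential graded algebra. We deduce that if this homology vanishes in $g$ consecutive positive degrees, then it vanishes in degrees $1,\dots,g$. In particular $R$ is Koszul whenever $k$ has finite linearity defect, which answers a question of Herzog and Iyengar. The same conclusion holds if a single nonzero module of the form $\fm M$, or a single integrally closed $\fm$-primary ideal, has finite linearity defect.
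\end{abstract}

\maketitle

\section{Introduction}

The linear part of a minimal free resolution was studied by D.~Eisenbud, G.~Fl{\o}ystad and F.-O.~Schreyer \cite{EFS}, who proved that over an exterior algebra it is exact in all large degrees. J.~Herzog and S.~Iyengar \cite{HI} considered the same construction over a commutative Noetherian local ring $(R,\fm,k)$. If $F^M$ is the minimal free resolution of a finitely generated module $M$, its linear part $\lin F^M$ is the complex over the tangent cone $A=\gr_{\fm}R$ obtained by replacing each entry of the differentials by its class in $\fm/\fm^2$. The {\it linearity defect} of $M$ is
$$\ld_R(M):=\sup\{i \mid H_i(\lin F^M)\neq 0\}.$$
The ring $R$ is called {\it Koszul} when $A$ is a Koszul algebra, and this is equivalent to $\ld_R(k)=0$. Herzog and Iyengar asked in \cite[1.14]{HI} whether
\begin{equation}\label{question}
\ld_R(k)<\infty \quad\Longrightarrow\quad \ld_R(k)=0 .
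\end{equation}

\vskip 2mm

For standard graded algebras they deduced \eqref{question} from the theorem of L.~L.~Avramov and I.~Peeva \cite{AP} that $k$ has finite regularity only over Koszul algebras. That argument does not carry over to local rings, where the resolutions of $k$ over $R$ and over $A$ may have different ranks. L.~M.~\c{S}ega \cite{Se} proved \eqref{question} when $\fm^3=0$, and for complete intersections and Golod rings with Cohen-Macaulay tangent cone. R.~Ahangari Maleki and M.~E.~Rossi \cite{MR} treated rings of homogeneous type, and Ahangari Maleki \cite{Ma} the case $\fm^4=0$. As far as we know the general case has remained open. We prove it here for every local ring, as a consequence of a stronger statement that involves only finitely many steps of the resolution.

\vskip 2mm

A related point of view appears in the work of J.~\`Alvarez Montaner and A.~Vahidi \cite{AV} on squarefree monomial ideals. Instead of recording only the last degree where the linear part fails to be exact, they measure the failure in every degree, and they recognize the resulting numbers as homological invariants of a different module. In their setting these are the Lyubeznik numbers of the Alexander dual ideal, whose alternating sum is $1$ (see \cite{Al}). In Section $3$ we obtain analogous results for the numbers
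$$h_i(R):=\dim_k H_i(\lin F^k).$$
We show that they are the Betti numbers of $A$ over a commutative differential graded algebra $B$, the quadratic part of the minimal model of $R$. We also show that their alternating sum, taken up to any place where $h_i(R)$ vanishes, is $1$.

\vskip 2mm

In Section $4$ we combine these two facts with a trace argument. The outcome, Theorem \ref{main}, is that for all $d\geq 0$ and $g\geq 1$
$$h_{d+1}(R)=\cdots=h_{d+g}(R)=0 \quad\Longrightarrow\quad h_{1}(R)=\cdots=h_{g}(R)=0 .$$
This gives \eqref{question}. It also shows that the runs of zeros in the sequence $h_i(R)$ have bounded length when $R$ is not Koszul, and that there are no zeros at all when $A$ is not defined by quadrics.

\vskip 2mm

In Section $5$ we replace $k$ by other modules. G.~Levin and W.~V.~Vasconcelos \cite{LV} proved that $R$ is regular if a nonzero module $\fm M$ has finite projective dimension, and L.~Ferraro \cite{Fe} proved that a standard graded algebra is Koszul if such a graded module has finite regularity. We obtain, over any local ring,
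$$\fm M\neq 0 \ \text{ and } \ \ld_R(\fm M)<\infty \quad\Longrightarrow\quad R \text{ is Koszul}.$$
The proof applies to all Burch submodules, in particular to integrally closed $\fm$-primary ideals. Section $6$ lists some problems that we leave open.

\section{Linear parts and differential graded algebras}

Throughout, $(R,\fm,k)$ is a commutative Noetherian local ring of embedding dimension $e$ and $A=\gr_\fm R$. We make no assumption on the characteristic. A power of an ideal with exponent $\leq 0$ is the unit ideal.

\subsection{Minimal complexes}
A complex $F$ of finitely generated free $R$-modules with $F_i=0$ for $i<0$ is {\it minimal} if $\partial F\subseteq \fm F$. It is then filtered by the subcomplexes $\Phi^pF$, $p\geq 0$, given by $(\Phi^pF)_i=\fm^{p-i}F_i$, and
$$\lin F=\bigoplus_{p\geq 0}F^{\langle p\rangle},\qquad F^{\langle p\rangle}:=\Phi^pF/\Phi^{p+1}F .$$
This is a complex of graded free $A$-modules whose $i$-th term is generated in degree $i$. Chain maps preserve the filtration, so $\lin$ is an additive functor on minimal complexes. Comparing matrices we get $\lin(F\otimes_RF')\cong \lin F\otimes_A\lin F'$.

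We will pass from an associated graded complex back to the filtered one by the usual approximation argument.

\begin{lemma}\label{approx}
Let $C$ be a complex of finitely generated modules over a Noetherian local ring $(Q,\fn)$. Let $\Phi^0\supseteq\Phi^1\supseteq\cdots$ be subcomplexes such that $(\Phi^p)_i\subseteq \fn^{p-2i}C_i$ for all $p,i$. If, for a given $i$, we have $H_i(\Phi^p/\Phi^{p+1})=0$ for all $p\geq q$, then $H_i(\Phi^q)=0$.
\end{lemma}

\begin{proof}
Let $z\in(\Phi^q)_i$ be a cycle. By induction on $p\geq q$, it is congruent modulo $\partial((\Phi^q)_{i+1})$ to a cycle in $(\Phi^p)_i$. Krull's intersection theorem shows that its class in $C_i/\partial((\Phi^q)_{i+1})$ is zero.
\end{proof}

\subsection{Semifree resolutions}\label{dg}
Our reference for differential graded (dg) algebra is \cite{Av}. All dg algebras are concentrated in nonnegative homological degrees and are {\it commutative}, meaning that $ab=(-1)^{|a||b|}ba$, and $a^2=0$ for $|a|$ odd. We call a dg module {\it semifree} if it vanishes in negative degrees and its underlying graded module is free. Tensoring with a semifree module preserves quasi-isomorphisms \cite[\S 1.3]{Av}.

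\vskip 2mm

We say that a dg $k$-algebra $B$ is {\it connected} if it has a second nonnegative grading, the internal one, which is preserved by $\partial$ and whose component of degree $0$ is $k$. Let $B^+$ be the ideal of elements of positive internal degree. A dg $B$-module $M$ that is nonnegatively graded in both senses has a {\it minimal semifree resolution}, that is, a quasi-isomorphism $P\to M$ with $P$ semifree and $\partial P\subseteq B^+P$. One builds it by induction on $i$, adding basis elements of degree $i$ that correspond to minimal homogeneous generators over $B_0$ of the $i$-th homology of the cone of the map constructed so far. The number of basis elements of degree $i$ is the Betti number
$$\beta_i^B(M):=\dim_k\Tor_i^B(M,k).$$
The construction shows that if $H_i(M)=0$ for $i<g$, then $\beta^B_i(M)=0$ for $i<g$.

\subsection{The quadratic part of the minimal model}\label{model}
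Completion changes neither $A$ nor $\lin F^k$, so when we study these objects we may assume that $R$ is complete. Write $R=Q/I$, with $(Q,\fn,k)$ regular local and $I\subseteq\fn^2$. By \cite[\S 7.2]{Av} the ring $R$ has a {\it minimal model}. This is a surjective quasi-isomorphism of dg $Q$-algebras
$$T=Q[x_1,x_2,\dots]\longrightarrow R$$
with the following properties. The variables have degrees $1\leq|x_1|\leq |x_2|\leq\cdots$, with finitely many in each degree. They are polynomial in even degree and exterior in odd degree. Finally,
$$\partial T\subseteq \fM^2,\qquad\text{where } \fM=\fn T+(x_1,x_2,\dots).$$

Let $G$ be a semifree dg $T$-module with $\partial G\subseteq\fM G$ and with finitely many basis elements in each degree. The Leibniz rule gives $\partial(\fM^jG)\subseteq\fM^{j+1}G$. Hence $(\Phi^pG)_i=(\fM^{p-i}G)_i$ defines subcomplexes of $G$, and we set
$$\lin G:=\bigoplus_{p\geq 0}\Phi^pG/\Phi^{p+1}G .$$
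The underlying module is $\gr_{\fM}G$, where the class of an element of $(\fM^jG)_i$ has internal degree $i+j$. A product of homological degree at most $i$ has at most $i$ factors of positive degree. Thus $(\Phi^pG)_i\subseteq\fn^{p-2i}G_i$, and Lemma \ref{approx} applies to $G$.

For $G=T$ we get a connected commutative dg $k$-algebra
$$B:=\lin T=(\gr_\fn Q)[x_1,x_2,\dots],$$
whose differential is given by the quadratic terms of the elements $\partial x_r$. This is the differential that describes the homotopy Lie algebra of $R$ (see \cite[\S 10.2]{Av}). In general $\lin G$ is a semifree dg $B$-module, and a basis of $G$ yields a basis of $\lin G$. The map $T\to R$ sends $\Phi^pT$ onto $\fm^p$, so it induces a surjection of dg algebras $B\to A$, with $A$ placed in homological degree $0$.

\section{Homology of the linear part}

In this Section $F=F^k$ and $h_i=h_i(R)=\dim_kH_i(\lin F)$. Notice that $H_0(\lin F)=k$.

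\subsection{A dictionary with Betti numbers}
We first interpret the homology of $\lin F$ in terms of the map $B\to A$.

\begin{proposition}\label{resolution}
There is a semifree dg $T$-module $G$, with finitely many basis elements in each degree, such that $G_0=Q$, $\partial G\subseteq \fM G$, and both $G\to k$ and $\lin G\to k$ are quasi-isomorphisms.
\end{proposition}

\begin{corollary}\label{dictionary}
For every $i$ we have $H_i(\lin F)\cong\Tor^B_i(A,k)$. Moreover
$$h_i=\beta_i^B(A)<\infty .$$
\end{corollary}

The module $G$ comes from the standard adjunction of variables (compare \cite[\S 7.2]{Av}). We give the details because we need to keep track of the filtration.

\begin{proof}[Proof of Proposition \ref{resolution}]
Let $T^{(r)}=Q[x_1,\dots,x_r]$ and $\fM_r=\fM\cap T^{(r)}$. We have $\partial T^{(r)}\subseteq\fM_r^2$, so the definitions of \S\ref{model} make sense over $T^{(r)}$. We construct an increasing sequence of commutative dg $T^{(r)}$-algebras $G^{(r)}$ such that:
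\begin{itemize}
\item[a)] $G^{(r)}$ is semifree over $T^{(r)}$, with finitely many basis elements in each degree, and $G^{(r)}_0=Q$;
\item[b)] $\partial G^{(r)}\subseteq\fM_rG^{(r)}$;
\item[c)] $\Phi^pG^{(r)}/\Phi^{p+1}G^{(r)}$ is exact for all $p\geq 1$.
\end{itemize}
For $G^{(0)}$ take the Koszul complex on a regular system of parameters of $Q$. Its linear part is the Koszul complex on the variables of the polynomial ring $\gr_\fn Q$, so c) holds.

Assume that $G^{(r)}$ is given and set $x=x_{r+1}$, $i=|x|$. The cycle $\partial x$ belongs to $(\fM_r^2G^{(r)})_{i-1}=(\Phi^{i+1}G^{(r)})_{i-1}$. By c) and Lemma \ref{approx},
$$\partial x=\partial w\qquad\text{for some } w\in(\Phi^{i+1}G^{(r)})_i=(\fM_rG^{(r)})_i .$$
Let $D$ be the following dg $\bZ$-algebra on variables $z$ and $y$ of degrees $i$ and $i+1$, with $\partial z=0$:
\begin{itemize}
\item[$\cdot$] if $i$ is even, $z$ is polynomial, $y$ is exterior and $\partial(z^ay)=z^{a+1}$;
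\item[$\cdot$] if $i$ is odd, $z$ is exterior, $y$ is a divided power variable and $\partial y^{(j)}=zy^{(j-1)}$.
\end{itemize}
In both cases the monomial basis splits $D$ as the direct sum of $\bZ\cdot 1$ and of complexes of the form $\bZ\xrightarrow{\ \cong\ }\bZ$.

Set $G^{(r+1)}=G^{(r)}\otimes_\bZ D$ and extend the structure map to $T^{(r+1)}$ by $x\mapsto z+w$. This is a morphism of dg algebras because $\partial(z+w)=\partial x$. The substitution $z\mapsto z+w$ is an automorphism of the graded $G^{(r)}$-algebra $G^{(r)}[z]$. Therefore a basis of $G^{(r)}$ over $T^{(r)}$ is also a basis of $G^{(r)}[z]$ over $T^{(r+1)}$. Multiplying it by $1,y$, or by the elements $y^{(j)}$, we extend it to a basis of $G^{(r+1)}$. This proves a).

Since $w\in\fM_rG^{(r)}$, we have
\begin{equation}\label{ideal}
\fM_{r+1}G^{(r+1)}=\fM_rG^{(r+1)}+zG^{(r+1)} ,
\end{equation}
and b) follows because $\partial D\subseteq zD$. For a basis monomial $\delta$ of $D$, let $p(\delta)$ be the sum of $|\delta|$ and the exponent of $z$ in $\delta$. Taking powers of the ideal \eqref{ideal} we find
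$$\Phi^pG^{(r+1)}=\bigoplus_\delta\ \Phi^{p-p(\delta)}G^{(r)}\otimes\delta ,$$
where $\Phi^q G^{(r)}=G^{(r)}$ for $q\leq 0$. The differential of $D$ preserves $p(\delta)$, so $\lin G^{(r+1)}\cong(\lin G^{(r)})\otimes_\bZ D$ as complexes with internal grading. The splitting of $D$ gives c).

Let $G$ be the union of the $G^{(r)}$. In each homological degree the modules and their filtrations are independent of $r$ for $r\gg0$, so $G$ satisfies a), b) and c) over $T$. We have $G/\Phi^1G=k$. Hence c) says that $\lin G\to k$ is a quasi-isomorphism. By Lemma \ref{approx} the complex $\Phi^1G$ is exact, so $G\to k$ is a quasi-isomorphism too.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dictionary}]
As $G$ is semifree, $G\to R\otimes_TG$ is a quasi-isomorphism. Thus $R\otimes_TG$ is a free resolution of $k$ over $R$. It is minimal because $\partial G\subseteq\fM G$, so we may identify it with $F$. The map $G\to F$ respects the filtrations and induces a chain map
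$$A\otimes_B\lin G\longrightarrow\lin F .$$
This map sends a basis to a basis, so it is an isomorphism. Since $\lin G$ is a semifree resolution of $k$ over $B$, we get $H_i(\lin F)\cong\Tor_i^B(A,k)$ as modules over $B_0=\gr_\fn Q$. The left hand side is finitely generated and the right hand side is annihilated by the homogeneous maximal ideal of $B_0$. Hence both have finite dimension over $k$.
\end{proof}

\subsection{The Euler characteristic}
The full alternating sum of the numbers $h_i$ is not defined in general. However, a single zero in the sequence determines the sum of the terms that precede it.

\begin{proposition}\label{euler}
If $h_{d+1}=0$ for some $d\geq0$, then $\sum_{i=0}^d(-1)^ih_i=1$.
\end{proposition}

\begin{proof}
For a complex $C$ with homology of finite length write $\chi_d(C)=\sum_{i=0}^d(-1)^i\ell(H_i(C))$. The complexes $C^p=F/\Phi^pF$ have finite length, $C^0=0$, and there are exact sequences
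$$0\longrightarrow F^{\langle p\rangle}\longrightarrow C^{p+1}\longrightarrow C^p\longrightarrow 0 .$$
By hypothesis $H_{d+1}(F^{\langle p\rangle})=0$ for all $p$, so $H_{d+1}(C^p)=0$ for all $p$ by induction. We obtain exact sequences
$$0\to H_d(F^{\langle p\rangle})\to H_d(C^{p+1})\to H_d(C^p)\to\cdots\to H_0(C^p)\to 0 ,$$
whence $\chi_d(C^{p+1})=\chi_d(C^p)+\chi_d(F^{\langle p\rangle})$.

Since $h_0,\dots,h_d$ are finite, there is $q$ such that $H_i(F^{\langle p\rangle})=0$ for all $i\leq d$ and $p\geq q$. Lemma \ref{approx} gives $H_i(\Phi^qF)=0$ for $i\leq d$, so $H_i(F)\cong H_i(C^q)$ for $i\leq d$. Therefore
$$\sum_{i=0}^d(-1)^ih_i=\sum_{p<q}\chi_d(F^{\langle p\rangle})=\chi_d(C^q)=\chi_d(F)=1 .\qedhere$$
\end{proof}

\section{Linearity defect of the residue field}

\subsection{Gaps in a sequence of Betti numbers}
By a theorem of M.~Auslander and D.~A.~Buchsbaum \cite{AB}, a module over a local ring that has a finite free resolution of nonzero Euler characteristic is faithful. We need a version for dg algebras in which the resolution is only assumed to have a gap. The proof uses the trace of a homothety, as in J.~Stallings' proof of Gottlieb's theorem \cite{St} and in the transfer of J.~C.~Becker and D.~H.~Gottlieb \cite{BG}.

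\begin{proposition}\label{trace}
Let $B$ be any connected commutative dg $k$-algebra and let $\varphi:B\to A$ be a surjection onto a connected dg algebra concentrated in homological degree $0$. Let $d\geq0$ and $g\geq1$, and assume that:
\begin{itemize}
\item[i)] $\beta_i^B(A)$ is finite for $i\leq d$ and is zero for $d<i\leq d+g$;
\item[ii)] the integer $\chi=\sum_{i=0}^d(-1)^i\beta_i^B(A)$ is nonzero in $k$.
\end{itemize}
Then $\beta_i^B(A)=0$ for $1\leq i\leq g$.
\end{proposition}

\begin{proof}
Let $\varepsilon:P\to A$ be a minimal semifree resolution. It is surjective, so $\Ker\varepsilon$ is exact. Let $P'\subseteq P$ be the dg submodule spanned by the basis elements of degree at most $d$, and set $N=P'\cap\Ker\varepsilon$. By i), the basis of $P'$ is finite and $P'_i=P_i$ for $i\leq d+g$. Thus $N$ agrees with $\Ker\varepsilon$ in these degrees, and
$$H_i(N)=0\qquad\text{for } i\leq d+g-1 .$$
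Filter $P'$ by the degrees of its basis elements. This filtration splits as a filtration of graded modules, so it induces a finite filtration of the complex $\Hom_B(P',N)$. The quotients are direct sums of shifts $\Sigma^{-i}N$ with $0\leq i\leq d$, and $H_s(\Sigma^{-i}N)=H_{s+i}(N)$. Hence
\begin{equation}\label{hom}
H_s(\Hom_B(P',N))=0\qquad\text{for } s\leq g-1 .
\end{equation}

Since $B$ is commutative and $P'$ has a finite basis, there is a $B$-linear chain map
$$\tr:\Hom_B(P',P')\cong P'\otimes_B\Hom_B(P',B)\cong\Hom_B(P',B)\otimes_BP'\longrightarrow B ,$$
where the last arrow is evaluation. The identity corresponds to $\sum_b b\otimes b^*$, with $b$ running over the basis, and exchanging the two factors introduces the sign $(-1)^{|b|}$. So $\tr(\id)=\chi$.

Now set $J=\Ker\varphi$ and let $z\in J_s$ be a cycle, with $0\leq s\leq g-1$. For $u\in P'$ we have $\varepsilon(zu)=\varphi(z)\varepsilon(u)=0$. Therefore $z\cdot\id$ is a cycle of degree $s$ in the subcomplex $\Hom_B(P',N)$ of $\Hom_B(P',P')$. By \eqref{hom} we can write $z\cdot\id=\partial f$, and then
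$$\chi\, z=\tr(z\cdot\id)=\partial(\tr f).$$
Here $\tr f\in B_{s+1}=J_{s+1}$ and $\chi$ is invertible, so $z$ is a boundary in $J$.

We have proved that $H_s(J)=0$ for $s\leq g-1$. By \S\ref{dg} it follows that $\Tor^B_s(J,k)=0$ for $s\leq g-1$. For $i\geq1$ the sequence $0\to J\to B\to A\to0$ embeds $\Tor_i^B(A,k)$ in $\Tor^B_{i-1}(J,k)$, and the result follows.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{main}
Let $(R,\fm,k)$ be a commutative Noetherian local ring and let $d\geq0$, $g\geq1$. If $H_i(\lin F^k)=0$ for $d<i\leq d+g$, then $H_i(\lin F^k)=0$ for $1\leq i\leq g$. In that case $\Tor_i^A(k,k)$ is concentrated in degree $i$ for all $i\leq g+1$.
\end{theorem}

\begin{proof}
We may assume that $R$ is complete. Consider the surjection $B\to A$ of \S\ref{model}. Corollary \ref{dictionary} gives $\beta_i^B(A)=h_i(R)$, so condition i) of Proposition \ref{trace} holds. Proposition \ref{euler} gives $\chi=1$, so condition ii) holds in every characteristic. We conclude that $h_1(R)=\cdots=h_g(R)=0$.

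The terms of $\lin F^k$ in homological degrees at most $g+1$ are then the beginning of a graded free resolution of $k$ over $A$. The $i$-th term is generated in degree $i$, which gives the last assertion.
\end{proof}

If $\ld_R(k)$ is finite we may take $d=\ld_R(k)$ and let $g$ be arbitrary. This answers the question of Herzog and Iyengar.

\begin{corollary}\label{HI}
If $\ld_R(k)<\infty$, then $\ld_R(k)=0$ and $R$ is Koszul.
\end{corollary}

For a ring that is not Koszul, the theorem bounds the runs of zeros in terms of the tangent cone alone.

\begin{corollary}\label{gaps}
Assume that $R$ is not Koszul and let $t\geq2$ be the least integer such that $\Tor^A_t(k,k)$ is not concentrated in degree $t$. Then among any $t-1$ consecutive positive integers there is an $i$ with $h_i(R)\neq0$. In particular, if $A$ is not defined by quadrics, then $h_i(R)\neq0$ for all $i\geq0$.
\end{corollary}

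\begin{proof}
Apply Theorem \ref{main} with $g=t-1$. If $A$ is not defined by quadrics, then $t=2$.
\end{proof}

\subsection{Examples}

\begin{example}
Consider the one-dimensional complete intersection
$$R=k[[u^6,u^7,u^{15}]]\cong k[[x,y,z]]/(xz-y^3,\ z^2-x^5).$$
In $A$ the initial form of $x$ is a parameter that annihilates the initial form of $z$, so $A$ is not Cohen-Macaulay. The minimal model of $R$ is the Koszul complex on the two equations, and $B$ is the Koszul complex on $xz,z^2$ over $k[x,y,z]$. The algebra $H_0(B)=k[x,y,z]/(xz,z^2)$, which is defined by all the quadratic relations of $A$, has dimension $2$. Hence $A$ is not defined by quadrics, and $H_i(\lin F^k)\neq0$ for every $i\geq0$.
\end{example}

\begin{example}
For every $g$, J.-E.~Roos \cite{Ro} constructed a commutative standard graded algebra that is not Koszul, although the resolution of its residue field is linear in the first $g+1$ steps. Its localization $R$ at the homogeneous maximal ideal has $h_1(R)=\cdots=h_g(R)=0$. Thus no run of zeros of a fixed length forces all local rings to be Koszul.
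\end{example}

\begin{remark}
Both the Euler characteristic and commutativity are needed. For $B=k[x]$ and $A=k[x]/(x^3)$ the Betti numbers are $1,1,0,0,\dots$, so Proposition \ref{trace} fails without ii). The enveloping algebra of the three-dimensional Heisenberg Lie algebra has two generators of degree one, two cubic relations and global dimension $3$. Its residue field has finite linearity defect, but the algebra is not Koszul.
\end{remark}

\section{Linearity defect of Burch submodules}

A submodule $N$ of a finitely generated $R$-module $M$ is a {\it Burch submodule} if
$$\fm(N:_M\fm)\neq\fm N .$$
The condition goes back to L.~Burch \cite{Bu}. It was studied for ideals by H.~Dao, T.~Kobayashi and R.~Takahashi \cite{DKT}, and for modules by S.~Dey and T.~Kobayashi \cite{DK}. A theme of these papers is that such modules detect homological properties in the same way as the residue field. We use the following form of this principle, where $K$ denotes the Koszul complex on a minimal system of generators of $\fm$.

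\begin{proposition}\label{summand}
If $N\subseteq M$ is a Burch submodule, then $F^k$ is a direct summand of the minimal complex $K\otimes_RF^N$.
\end{proposition}

\begin{proof}
Choose $u\in(N:_M\fm)$ with $\fm u\not\subseteq\fm N$. There is a basis element $v\in K_1$ such that $a=\partial v$ satisfies $au\notin\fm N$. In particular $u\notin N$, so the module $N'=N+Ru$ has $N'/N\cong k$. Consider the exact sequence
$$0\longrightarrow K\otimes_RN\longrightarrow K\otimes_RN'\longrightarrow K\otimes_Rk\longrightarrow0 .$$
The complex $K\otimes_Rk$ has zero differential, so $v\otimes\overline u$ spans a subcomplex isomorphic to $\Sigma k$. Its preimage is an extension of $\Sigma k$ by $K\otimes_RN$. The connecting morphism of this extension is a morphism $k\to K\otimes_RN$ in the derived category of $R$. Up to sign, it sends $1$ to the class of $au$ in $H_0(K\otimes_RN)=N/\fm N$.

This class is nonzero, so there is a chain map $K\otimes_RN\to N/\fm N\to k$ that does not vanish on it. Represent the two morphisms by chain maps
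$$F^k\longrightarrow K\otimes_RF^N\longrightarrow F^k .$$
Their composition induces an automorphism of $H_0(F^k)=k$. Since $F^k$ is a minimal free resolution, the composition is an automorphism of $F^k$.
\end{proof}

\begin{theorem}\label{burch}
Let $N$ be a Burch submodule of a finitely generated $R$-module and let $d\geq0$, $g\geq1$. If $H_i(\lin F^N)=0$ for $d<i\leq d+e+g$, then $H_i(\lin F^k)=0$ for $1\leq i\leq g$. In particular, if $\ld_R(N)<\infty$, then $R$ is Koszul.
\end{theorem}

\begin{proof}
By Proposition \ref{summand}, the complex $\lin F^k$ is a direct summand of $\lin K\otimes_A\lin F^N$. The latter has a finite filtration whose quotients are direct sums of shifts $\Sigma^j\lin F^N$, with $0\leq j\leq e$. Hence $H_i(\lin F^k)=0$ for $d+e<i\leq d+e+g$, and Theorem \ref{main} applies.
\end{proof}

We collect the resulting characterizations of Koszul rings.

\begin{corollary}
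Let $(R,\fm,k)$ be a commutative Noetherian local ring that is not a field. The following are equivalent:
\begin{itemize}
\item[i)] $R$ is Koszul.
\item[ii)] $\ld_R(k)<\infty$.
\item[iii)] $\ld_R(\fm^n)<\infty$ for some $n\geq1$ with $\fm^n\neq0$.
\item[iv)] $\ld_R(\fm M)<\infty$ for some finitely generated module $M$ with $\fm M\neq0$.
\item[v)] $\ld_R(I)<\infty$ for some integrally closed $\fm$-primary ideal $I$.
\end{itemize}
\end{corollary}

\begin{proof}
If $R$ is Koszul then $\ld_R(k)=0$ (see \cite[\S1]{HI}), so i) implies ii). The resolution of $\fm$ is a shifted truncation of $F^k$, so ii) implies iii) and v), with $n=1$ and $I=\fm$. Clearly iii) implies iv). By Theorem \ref{burch} it remains to see that the modules in iv) and v) are Burch submodules.

In iv) we have $(\fm M:_M\fm)=M$, and $\fm M\neq\fm^2M$ by Nakayama's lemma.

In v), if $\dim R=0$ then $I=\fm$ and we are in the previous case. Assume $\dim R>0$ and choose $u\in(I:\fm)\setminus I$. If $\fm u\subseteq\fm I$, the determinant trick gives an element $f=u^r+a_1u^{r-1}+\cdots+a_r$, with $a_j\in I^j$, that annihilates $\fm$. As $\fm$ is not a minimal prime, $f$ is nilpotent. Then $u$ is integral over $I$, a contradiction. So $\fm(I:\fm)\neq\fm I$.
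\end{proof}

\section{Questions}

We end with three problems suggested by these results.

\vskip 2mm

$\bullet$ {\bf Existence of gaps:} Theorem \ref{main} says that no run of zeros in $h_1(R),h_2(R),\dots$ is longer than the initial one. We do not know any ring with $h_i(R)\neq0$ and $h_{i+1}(R)=0$ for some $i\geq1$. By Corollary \ref{gaps}, the tangent cone of such a ring would be defined by quadrics.

\vskip 2mm

$\bullet$ {\bf Size of the homology:} Our argument detects the nonvanishing of the numbers $h_i(R)$ but gives no estimate for them. It would be interesting to know how they grow, and which tables of graded Betti numbers $\dim_k\Tor_i^B(A,k)_p$ occur. These tables play here the role that Lyubeznik tables play in \cite{AV}.

\vskip 2mm

$\bullet$ {\bf Other test modules:} The embedding dimension enters Theorem \ref{burch} only through the length of the Koszul complex, and we do not know whether it can be replaced by an absolute constant. One may also ask whether $R$ must be Koszul when a nonzero quotient of a syzygy module of $k$ has finite linearity defect.

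\end{document}
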